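\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\re}{\operatorname{Re}}

\title[On multi-solitary waves of arbitrary amplitude]{On multi-solitary waves of arbitrary amplitude on two-dimensional rotational flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

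\begin{abstract}
We consider gravity water waves without surface tension in a two-dimensional channel of finite depth, on water at rest or on a shear flow without growing normal modes. We prove that any finite family of unidirectional solitary waves with different speeds, subject to the Taylor sign condition, gives the large time asymptotics of an exact solution to the free boundary Euler equations. The waves may be large, degenerate or unstable. In the irrotational case the conditions on the flow and on the sign hold automatically. We also describe all solutions which approach a given family exponentially: there is exactly one if and only if every wave of the family is spectrally stable. The proof rests on a resolvent estimate which is valid at all amplitudes.
\end{abstract}

\maketitle

\section{Introduction}

We consider gravity waves on an ideal fluid in a two-dimensional channel with a flat bottom. There is no surface tension, and the flow may have vorticity. Solitary waves in such a channel form global branches, constructed by Amick and Toland \cite{AT} for irrotational flows and by Wheeler \cite{Wh} for rotational ones. Far along a branch the waves lose the good properties which they have at small amplitude. Plotnikov \cite{Pl} disproved Ovsyannikov's conjecture that an irrotational solitary wave is determined by its mass flux and Bernoulli constant. Kozlov \cite{Koz} did the same for rotational flows, assuming that the branch approaches an extreme wave. In both proofs the Fr\'echet derivative degenerates and acquires new negative eigenvalues. Large waves are also expected to be unstable, see Tanaka \cite{Ta} and Lin \cite{Lin}.

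Much of the interest in solitary waves comes from the expectation that a general disturbance splits, for large time, into several such waves and a dispersive remainder. This raises two questions. Which solitary waves can appear together in one solution? And, in the spirit of Ovsyannikov's problem, do they determine this solution? We answer both questions for solutions which converge exponentially to a sum of waves with different speeds.

For semilinear dispersive equations such solutions are well studied. We mention Martel \cite{Ma} for stable solitons, C\^ote, Martel and Merle \cite{CMM} and Combet \cite{Co} for existence and classification in the unstable case, and C\^ote and Le Coz \cite{CL} and C\^ote and Martel \cite{CM} for excited states. For water waves the closest result is due to Ming, Rousset and Tzvetkov \cite{MRT}. They superpose irrotational waves of small amplitude in the presence of strong surface tension, where the energy is coercive up to finitely many directions. Without surface tension this coercivity fails at every amplitude. We know of no earlier construction for large water waves or for flows with vorticity.

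\subsection{Statement of the main result}

After a scaling the gravitational constant, the density and the undisturbed depth are equal to $1$. The fluid occupies the domain $D_\eta=\{-1<Y<\eta(X,t)\}$. Its velocity $\mathbf u=(u_1,u_2)$ and pressure $P$ satisfy
\begin{equation}\label{Euler}
\begin{aligned}
&\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla(P+Y)=0,\quad \operatorname{div}\mathbf u=0&&\text{in }D_\eta,\\
&\eta_t+u_1\eta_X=u_2,\quad P=0&&\text{for }Y=\eta,\\
&u_2=0&&\text{for }Y=-1.
\end{aligned}
\end{equation}
The state at infinity is a shear flow $\eta=0$, $\mathbf u=(u_0(Y),0)$, where $u_0\in C^\infty[-1,0]$. We choose the frame so that $u_0(0)=0$. We assume that this flow has no growing normal modes:

\medskip
\noindent(S) \emph{For real $\xi\ne0$ and non-real $c$ the Rayleigh problem}
\begin{equation}\label{Ray}
(u_0-c)(\phi''-\xi^2\phi)=u_0''\phi,\quad \phi(-1)=0,\quad c^2\phi'(0)=(1-cu_0'(0))\phi(0)
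\end{equation}
\emph{has only the zero solution.}
\medskip

We map the strip $\Pi=\R\times(-1,0)$ onto $D_\eta$ by $X=x$, $Y=z+(1+z)\eta$. A function and its pull-back are denoted by the same letter. From now on the subscripts $X,Y$ denote derivatives in the physical variables, and $x,z,t$ derivatives in the new ones. Let $w$ and $B$ be the values of $u_1$ and $u_2$ on the surface and let $\omega=\partial_Xu_2-\partial_Yu_1$. Our unknown is
$$
U=(\eta,v,\varpi),\qquad v=w+\eta_xB,\qquad \varpi=\omega+u_0'(z).
$$
The velocity $\mathbf u=(\psi_Y,-\psi_X)$ is recovered from the problem
$$
-\Delta\psi=\omega\ \text{ in }D_\eta,\qquad \psi=0\ \text{ for }Y=-1,\qquad \psi_Y-\eta_x\psi_X=v\ \text{ for }Y=\eta,
$$
where $\psi-\psi_0(z)\in H^1(\Pi)$ and $\psi_0(z)=\int_{-1}^zu_0$. System \eqref{Euler} becomes
\begin{equation}\label{eq}
\cE(U):=U_t-\cF(U)=0,
\end{equation}
where
\begin{gather*}
\cF_1=B-w\eta_x,\qquad \cF_2=-\partial_x\Big(\eta+wv-\frac{w^2+B^2}2\Big),\\
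\cF_3=-u_1\omega_x-b\,\omega_z,\qquad b=\frac{u_2-(1+z)(\cF_1+u_1\eta_x)}{1+\eta}.
\end{gather*}
The third equation is the transport of vorticity, which is equivalent to the existence of the pressure. The second one says that the pressure is constant along the surface. Note that $b=0$ on $\partial\Pi$ and that $U=0$ is the shear flow.

By a \emph{solitary wave} with speed $c$ we mean a nonzero solution depending on $(x-ct,z)$ and tending uniformly to the shear flow at infinity. We require that its profile and stream function have bounded $C^{2,\gamma}$ norms for some $\gamma>0$, and that it is unidirectional: $\inf|u_1-c|>0$. The \emph{Taylor sign condition}, which is the usual condition for well-posedness of \eqref{Euler}, reads
\begin{equation}\label{Tay}
-P_Y>0\quad\text{on the surface.}
\end{equation}

We put $\cH^k=H^k(\R)\times H^k(\R)\times H^k(\Pi)$ and $\cH^\infty=\bigcap_k\cH^k$. All Sobolev norms of order $k$ are denoted by $\|\cdot\|_k$. For $\mu\ge0$ the class $\cD(\mu)$ consists of continuous functions $H$ from some half-line $[T,\infty)$ to $\cH^\infty$ such that
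$$
\|H(t)\|_k\le C_ke^{-\mu t}\quad\text{for every }k.
$$
We put $\cD(\infty)=\bigcap_\mu\cD(\mu)$ and identify functions which coincide for large $t$.

Let $Q_j=Q_j(x-c_jt,z)$, $j=1,\dots,n$, $n\ge2$, be solitary waves on the same shear flow, with arbitrary positions of the crests. Let $Q=Q_1+\dots+Q_n$. A solution $U$ of \eqref{eq} is called a \emph{multi-solitary wave} if $U-Q\in\cD(\mu)$ for some $\mu>0$. The main result is the following

\begin{theorem}\label{T1}
Let {\rm(S)} hold. Suppose that the waves $Q_1,\dots,Q_n$ satisfy \eqref{Tay} and have pairwise different speeds. Then there exist $T$, $\mu>0$ and a smooth solution $U$ of \eqref{eq} on $[T,\infty)$ such that
$$
\Big\|U(t)-\sum_{j=1}^nQ_j(\cdot-c_jt)\Big\|_k\le C_ke^{-\mu t}\quad\text{for all $t\ge T$ and all $k$.}
$$
\end{theorem}

The speeds may have either sign. If $u_0=0$, then (S) and \eqref{Tay} hold by Proposition \ref{P1} below. The vorticity of $U$ is then zero, because it is constant along particle paths and tends uniformly to zero. This gives

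\begin{corollary}
Any irrotational solitary gravity waves with different speeds, on water of the same depth, are the asymptotics of an irrotational solution of \eqref{Euler}. The waves may be arbitrarily close to the extreme one.
\end{corollary}

To describe all multi-solitary waves, denote by $\cN_j$ the space of solutions of the linearized equation $H_t=d\cF(Q_j)H$ which belong to $\cD(\mu)$ for some $\mu>0$. We show in Lemma \ref{Lone} that these are finite sums of terms $t^pe^{\lambda t}V(x-c_jt,z)$. Here $\re\lambda<0$ and $\lambda$ is an eigenvalue of $c_j\partial_x+d\cF(Q_j)$ in $\cH^\infty$. The wave is called \emph{spectrally stable} if this operator has no eigenvalues with $\re\lambda>0$. The wave is symmetric and \eqref{eq} is invariant under $(x,t)\mapsto(-x,-t)$, so the eigenvalues come in pairs $\pm\lambda$. Hence spectral stability is equivalent to $\cN_j=\{0\}$.

For nonzero $N=(N_1,\dots,N_n)\in\cN_1\times\dots\times\cN_n$ let $\rho(N)$ be the least value of $-\re\lambda$ among the exponents which occur in $N$.

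\begin{theorem}\label{T2}
Under the assumptions of Theorem \ref{T1} let $U$ be a multi-solitary wave.

{\rm(i)} For every $N\ne0$ there exists a multi-solitary wave $U'\ne U$ such that
\begin{equation}\label{class}
U'-U-\sum_jN_j\in\cD(\mu)\quad\text{for some }\mu>\rho(N).
\end{equation}

{\rm(ii)} Every multi-solitary wave $U'\neq U$ satisfies \eqref{class} with some $N\ne0$.

In particular, the multi-solitary wave is unique if and only if all waves $Q_j$ are spectrally stable.
\end{theorem}

\begin{remark}
(i) Small irrotational waves are spectrally stable by Pego and Sun \cite{PS}.

(ii) Reversing $x$ and $t$, we obtain the same theorems for $t\to-\infty$. They say nothing about the outcome of the subsequent collision.

(iii) Waves with equal speeds are not covered. Thus either wave of one of Plotnikov's pairs may be used in Theorem \ref{T1}, but not both at once.
\end{remark}

\subsection{Main steps of the proof}

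The sum $Q$ solves \eqref{eq} up to an error $O(e^{-\mu t})$, where $\mu$ may be small. The energy estimate for the linearized equation allows growth like $e^{Ct}$ with a large $C$. We close the gap between these rates without any information on stability.

In the frame of a unidirectional wave, both the vorticity and the short surface waves are swept through the wave in one direction. With the help of a monotone weight we deduce that, away from the imaginary axis, the resolvent is meromorphic and bounded at infinity (Sect.~\ref{S3}). The equation linearized at one wave can therefore be solved with an arbitrarily small loss in the exponential rate, wherever the eigenvalues lie. The solution is exponentially localized near this wave, so its interaction with the other waves gains a fixed amount in the rate. Repeating this step, we make the error decay faster than every exponential. A Nash--Moser iteration removes it (Sect.~\ref{S4}).

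Several tools are borrowed. Approximate solutions of high order go back to Grenier \cite{Gr}, and were used for multi-solitons in \cite{CL,MRT}. The change of unknown in Sect.~\ref{S22} is Alinhac's good unknown, applied to water waves by Lannes \cite{La}. The monotone weight is an escape function, as in Doi \cite{Doi}. For Nash--Moser iteration with an approximate inverse see \cite{Ze,Ha}.

\subsection{Shear flows and solitary waves}

The following facts are essentially known.

\begin{proposition}\label{P1}
{\rm(i)} Condition {\rm(S)} holds if $u_0u_0''\ge0$, in particular for constant vorticity.

{\rm(ii)} Every solitary wave is smooth, and it is even after a translation. For some $\delta>0$ the wave and all its derivatives are $O(e^{-\delta|x-ct|})$.

{\rm(iii)} Condition \eqref{Tay} holds if $cu_0'\ge0$.
\end{proposition}

\begin{proof}
(i) A solution of \eqref{Ray} satisfies
$$
c\int_{-1}^0\Big(|\phi'|^2+\xi^2|\phi|^2+\frac{u_0''|\phi|^2}{u_0-c}\Big)dY=\Big(\frac1c-u_0'(0)\Big)|\phi(0)|^2.
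$$
We take imaginary parts and divide by $\operatorname{Im}c$. This gives
$$
\int_{-1}^0\Big(|\phi'|^2+\xi^2|\phi|^2+\frac{u_0u_0''|\phi|^2}{|u_0-c|^2}\Big)dY=-\frac{|\phi(0)|^2}{|c|^2},
$$
and hence $\phi=0$.

(ii) Every unidirectional solitary wave is supercritical and symmetric, see \cite{KLW,Hur}. In the partial hodograph variables its height function converges exponentially in $C^{2,\gamma}$ to that of the shear flow, see \cite{Hur} and \cite[Sect.~2.2]{Koz}. The vorticity function is smooth, since it is determined by $u_0$. So Schauder estimates bound all derivatives uniformly. By interpolation they all decay with half of the original rate.

(iii) We argue as in Varvaruca \cite{Va}. Let $\mathbf V=(u_1-c,u_2)$, $\mathbf V^\perp=(-u_2,u_1-c)$, and let $J$ be the Jacobi matrix of $\mathbf V$. For $p=P+Y$ we have $\nabla p=-J\mathbf V$ and $\Delta p=2\det J$. Since $J^2=-(\det J)I$ and $J^T\mathbf V=J\mathbf V-\omega\mathbf V^\perp$, we get
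$$
|\mathbf V|^2\Delta p=-2\nabla p\cdot(\nabla p+\omega\mathbf V^\perp).
$$
Hence $\Delta P+\mathbf b\cdot\nabla P=-2|\mathbf V|^{-2}(1+\omega(u_1-c))$ with a bounded field $\mathbf b$. The right-hand side is negative, because $\omega$ takes the values of $-u_0'$ and $u_1-c$ has the sign of $-c$. Moreover $P=0$ on the surface, $P_Y=-1$ on the bottom, and $P\to-Y$ at infinity. The maximum principle and the Hopf lemma give $P>0$ in the fluid and \eqref{Tay}.
\end{proof}

\section{Some properties of the equations}\label{S2}

We put $\|f\|_{k,\alpha}=\|e^{\alpha x}f\|_k$, $D=-i\partial_x$ and
$$
\Lambda=\Big(\frac{\tanh D}{D}\Big)^{1/2},\qquad \Gamma=\Lambda\partial_x .
$$
The operator $\Gamma$ is skew-adjoint and has order $1/2$. We use freely the interpolation inequalities, Moser's estimate for compositions, and the inequality
\begin{equation}\label{prod}
\|fh\|_k\le C_k(\|f\|_2\|h\|_k+\|f\|_{k+2}\|h\|_0).
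\end{equation}
Let $\ell_0$ be a sufficiently large absolute integer and
$$
\cO=\{U\in\cH^\infty:\ 1+\eta\ge d_0,\ \|U\|_{\ell_0}\le K_0\}.
$$
We choose $d_0,K_0>0$ so that, for large $t$, this convex set contains all $U\in\cH^\infty$ within a fixed $\cH^{\ell_0}$-distance of the functions $\sum s_jQ_j(t)$, $0\le s_j\le1$. In this section $U\in\cO$, and the constants are uniform on $\cO$.

\subsection{Elliptic estimates}

Denote by $\Psi=\Psi(\eta)[\vartheta,g]$ the $H^1$ solution of
$$
-\Delta\Psi=\vartheta\ \text{ in }D_\eta,\qquad \Psi=0\ \text{ for }Y=-1,\qquad \Psi_Y-\eta_x\Psi_X=g\ \text{ for }Y=\eta .
$$

\begin{lemma}\label{Lell}
There exists $\alpha_0>0$ such that for $|\alpha|\le\alpha_0$ and $k\ge0$
\begin{equation}\label{ell}
\|\Psi\|_{k+1,\alpha}\le C_k\big(\|\vartheta\|_{(k-1)_+,\alpha}+\|g\|_{k-\frac12,\alpha}+\|\eta\|_{k+4}(\|\vartheta\|_{0,\alpha}+\|g\|_{-\frac12,\alpha})\big).
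\end{equation}
Moreover
\begin{equation}\label{smooth}
\partial_x\Psi(\eta)[0,g]\big|_{z=0}=\partial_x\Lambda^2g+R(\eta)g,\qquad \|R(\eta)g\|_k\le C_k(1+\|\eta\|_{k+4})\|g\|_{-1}.
\end{equation}
\end{lemma}

\begin{proof}
In $\Pi$ the equation has the form $-\operatorname{div}(\mathbf A\nabla\Psi)=(1+\eta)\vartheta$, and $g$ is the conormal derivative. The matrix $\mathbf A$ is uniformly positive and is a smooth function of $z,\eta,\eta_x$. By the Poincar\'e inequality its form is coercive on functions from $H^1(\Pi)$ vanishing for $z=-1$. Conjugation by $e^{\alpha x}$ changes the form by $O(|\alpha|)$. This gives \eqref{ell} for $k=0$. For $k\ge1$ we differentiate in $x$, recover the $z$-derivatives from the equation and use \eqref{prod}.

To prove \eqref{smooth}, we map $D_\eta$ conformally onto a horizontal strip of width $1$, preserving the ends. Let $\kappa(x)$ be the real part of the image of the point $(x,\eta(x))$. The imaginary part of the map is a bounded harmonic function with constant boundary values. The Hopf lemma and the Schauder estimates, differentiated in the same way, give
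$$
C^{-1}\le\kappa'\le C,\qquad \|\kappa'\|_{C^p}\le C_p(1+\|\eta\|_{p+2}).
$$
The operator $\partial_x\Lambda^2=i\tanh D$ is the convolution with $-\mathrm{p.v.}\,h(s)/s$, where $h(s)=s/(2\sinh(\pi s/2))$. By conformal invariance $R(\eta)$ has the kernel
$$
\frac{h(x-x')-\kappa'(x)\,\bar\kappa^{-1}h(\bar\kappa\cdot(x-x'))}{x-x'},\qquad \bar\kappa=\int_0^1\kappa'(x'+s(x-x'))\,ds .
$$
The numerator vanishes for $x=x'$, and $h$ decays exponentially with all derivatives. Hence the derivatives of the kernel of order at most $k+1$ are bounded by $C_k(1+\|\kappa'\|_{C^{k+2}})e^{-|x-x'|/C}$. The Schur test completes the proof.
\end{proof}

We introduce the function
$$
a(U)=1+dB(U)[\cF(U)]+wB_x .
$$
For a solution it equals $-P_Y$ on the surface, by the vertical component of \eqref{Euler}.

\begin{lemma}\label{Ltame}
Let $E$ be one of the maps $\cF$, $w$, $B$, $b$, $u_1-u_0(z)$, $a-1$. Then $E$ is smooth, $E(0)=0$, and for $p=0,1,2$
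\begin{equation}\label{tame}
\|d^pE(U)[H_1,\dots,H_p]\|_k\le C_k\Big(\sum_i\|H_i\|_{k+\ell_0}\prod_{l\ne i}\|H_l\|_{\ell_0}+\|U\|_{k+\ell_0}\prod_l\|H_l\|_{\ell_0}\Big).
\end{equation}
If $|\alpha_1|,|\alpha_2|\le\alpha_0/2$, then, with a constant depending on $k$ and $\|U\|_{k+\ell_0}$,
\begin{equation}\label{local}
\|d^2E(U)[H_1,H_2]\|_{k,\alpha_1+\alpha_2}\le C\|H_1\|_{k+\ell_0,\alpha_1}\|H_2\|_{k+\ell_0,\alpha_2}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\psi-\psi_0(z)$ has the form $\Psi(\eta)[\vartheta,g]$, where $\vartheta$ and $g$ are smooth functions of $z,\eta,\eta_x,\eta_{xx},v,\varpi$ vanishing for $U=0$. So each $E$ is obtained from $U$ by finitely many of the following operations:
\begin{itemize}
\item differentiation, restriction to $z=0$, and extension independent of $z$;
\item substitution into a smooth function $f(z,\cdot)$ with $f(z,0)=0$;
\item application of $\Psi(\eta)$.
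\end{itemize}
The operator $\Psi(\eta)$ is the inverse of a smooth family of isomorphisms. Therefore it is smooth in $\eta$, and its derivative is expressed by the same operations. Thus $d^pE$ is a finite sum of such expressions, each of which is linear in every $H_i$. Each operation satisfies a tame estimate with a fixed loss of derivatives, and this gives \eqref{tame}. Each linear operation preserves the weight $e^{\alpha x}$, while in a product the weights are multiplied. This gives \eqref{local}.
\end{proof}

\subsection{The Fr\'echet derivative}\label{S22}

For $H=(\zeta,\dot v,\dot\varpi)$ we introduce the new unknown
$$
Z=(\zeta,\nu,\vartheta)=\cT(U)H:=\big(\zeta,\ \Lambda(\dot v-(B\zeta)_x),\ \dot\varpi-(1+z)\omega_Y\zeta\big).
$$
The operator $\cT(U)$ is triangular, and both it and its inverse lose at most one derivative. Let $\omega_s$ be the vorticity on the surface. We put $g=\Lambda^{-1}\nu+\omega_s\zeta$, $\Psi=\Psi(\eta)[\vartheta,g]$ and
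$$
\cA(U)Z=-\Big((w\zeta+\Psi|_{z=0})_x,\ \ \Gamma(w\Lambda^{-1}\nu+a\zeta),\ \ u_1\vartheta_x+b\vartheta_z+\Psi_Y\omega_X-\Psi_X\omega_Y\Big).
$$

\begin{lemma}\label{Lgood}
For an arbitrary function $U(t)$,
\begin{equation}\label{good}
H_t-d\cF(U)H=\cT(U)^{-1}(\partial_t-\cA(U))\cT(U)H+e(U)[\cE(U),H],
\end{equation}
where $e(U)$ is a bilinear map satisfying the estimate \eqref{tame} with $p=2$.
\end{lemma}

\begin{proof}
We denote by a dot the derivative in the direction $H$ at fixed $(x,z)$. The variations of $\omega$ and $\psi$ at fixed $(X,Y)$ are $\vartheta$ and $\dot\psi-(1+z)\psi_Y\zeta$. Since $\partial_Yu_1+\eta_x\partial_Yu_2=B_x-\omega_s$ on the surface, the second of them has the Neumann data $\dot v-(B\zeta)_x+\omega_s\zeta=g$. So it equals $\Psi$. From $\cF_1=-(\psi|_{z=0})_x$ we obtain
$$
\dot\cE_1=\zeta_t+(w\zeta+\Psi|_{z=0})_x .
$$
The variation of $wv-(w^2+B^2)/2$ is $w\dot v-B(\dot B-\eta_x\dot w)=w\dot v-B(\dot\cF_1+w\zeta_x)$. Hence
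$$
\dot\cE_2-(B\dot\cE_1)_x=\Lambda^{-1}\nu_t+\big(w\Lambda^{-1}\nu+(1+B_t+wB_x)\zeta\big)_x ,
$$
and here $1+B_t+wB_x=a+dB(U)[\cE]$.

Finally, the material derivative in $\Pi$ is $\mathrm D_t=\partial_t+u_1\partial_x+b\partial_z-(1+z)\cE_1\partial_Y$. Thus $r:=\mathrm D_t\omega=\cE_3-(1+z)\omega_Y\cE_1$. Varying both expressions for $r$, we get
$$
\mathrm D_t\vartheta+\Psi_Y\omega_X-\Psi_X\omega_Y+(1+z)r_Y\zeta=\dot\cE_3-(1+z)\omega_Y\dot\cE_1-(1+z)(\omega_Y)^{\textstyle\cdot}\,\cE_1 .
$$
These three identities say that $\cT\dot\cE=Z_t-\cA Z$ up to terms bilinear in $\cE$ and $H$. Those terms are built from the operations listed in the proof of Lemma \ref{Ltame}.
\end{proof}

Using \eqref{smooth}, we write $\cA=-\cA_1-\cA_2-\cA_3$, where
\begin{equation}\label{split}
\begin{aligned}
\cA_1Z&=\big(w\zeta_x+\Gamma\nu,\ \ w\nu_x+\Gamma(a\zeta),\ \ u_1\vartheta_x+b\vartheta_z\big),\\
\cA_2Z&=\big(w_x\zeta+\partial_x\Lambda^2(\omega_s\zeta),\ \ [\Gamma,w]\Lambda^{-1}\nu,\ \ \Psi_Y\omega_X-\Psi_X\omega_Y\big),\\
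\cA_3Z&=\big(R(\eta)g+\partial_x\Psi(\eta)[\vartheta,0]|_{z=0},\ \ 0,\ \ 0\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{Lenergy}
Let $\ell_1=2\ell_0$. Suppose that $U$ is a $C^1$ function of $t$ with values in $\cO$, and that $a(U)\ge a_0>0$ and $\|U\|_{\ell_1}+\|U_t\|_{\ell_1}\le K_1$. Then the Cauchy problem for $Z_t=\cA(U)Z+F$ is uniquely solvable in $\cH^\infty$ in both directions of time. There are norms $e_k(t)$ of the solution, uniformly equivalent to $\|Z(t)\|_k$, such that
\begin{equation}\label{energy}
|e_k'|\le C_k\big(e_k+\|U\|_{k+\ell_1}e_0+\|F\|_k\big),\qquad |e_0'|\le C_0(e_0+\|F\|_0).
\end{equation}
The constants depend only on $k$, $a_0$, $K_1$ and $\cO$.
\end{lemma}

\begin{proof}
On the Fourier side the kernel of $[\Gamma,w]\Lambda^{-1}$ is bounded by $C(1+|\xi-\xi'|)^{3/2}|\widehat w(\xi-\xi')|$. Together with Lemmas \ref{Lell} and \ref{Ltame} this gives
$$
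\|\cA_2Z\|_k+\|\cA_3Z\|_k\le C_k(\|Z\|_k+\|U\|_{k+\ell_1}\|Z\|_0).
$$
Let
$$
e_k^2=\sum_{i\le k}\int_\R\big(a|\partial_x^i\zeta|^2+|\partial_x^i\nu|^2\big)dx+\|\vartheta\|_k^2 .
$$
In the derivative of $e_k^2$ the two terms with $\Gamma$ cancel up to $\Gamma[\partial_x^i,a]\zeta$, which is of order $i-1/2$ in $\zeta$. The transport terms are integrated by parts, and no boundary terms appear since $b=0$ on $\partial\Pi$. The commutators are estimated by \eqref{prod}, and $a_t=da(U)[U_t]$ is bounded. This proves \eqref{energy}.

The equation $Z_t+\cA_1Z=0$ splits into a symmetrizable system on $\R$, solved by Friedrichs' regularization, and a transport equation, solved by characteristics. The bounded operators $\cA_2$ and $\cA_3$ are added by Duhamel's formula.
\end{proof}

\section{Analysis of the linearized problem}\label{S3}

\subsection{The resolvent estimate}

In this and the next subsection $(V,c)$ is either the profile and the speed of one of the waves $Q_j$, or $V=0$ and $c$ is any real number. The operator
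$$
\cA_c=c\partial_x+\cA(V)=\cT(V)\big(c\partial_x+d\cF(V)\big)\cT(V)^{-1}
$$
does not depend on $t$. By Lemma \ref{Lenergy} it generates a strongly continuous group in the complexification of each $\cH^k$. The space $\cH^\infty$ is dense and invariant, and hence it is a core.

\begin{proposition}\label{Pkey}
Let $k\ge1$ and $\mu>0$. There exists $C$ such that for $\re\lambda\le-\mu$
\begin{equation}\label{key}
\|Z\|_k\le C\big(\|(\lambda-\cA_c)Z\|_k+\|Z\|_0\big).
\end{equation}
For large $|\lambda|$ the last term can be omitted.
\end{proposition}

\begin{proof}
It suffices to consider $Z\in\cH^\infty$. For $0<\varepsilon<1$ we introduce the Hermitian form
$$
(Z,Z)_\varepsilon=\int_\R\big(a|\partial_x^k\zeta|^2+|\partial_x^k\nu|^2\big)dx+\sum_{i+j=k}\varepsilon^{2j+2}\int_\Pi|\partial_x^i\partial_z^j\vartheta|^2dx\,dz .
$$
Let $\beta(x)=1/\cosh(\delta x)$, with $\delta$ from Proposition \ref{P1}. Denote by $I(Z)$ the same expression with the factor $\beta$ under the integrals. We call a term \emph{negligible} if it is bounded by $C\|Z\|_k^{3/2}\|Z\|_{k-1}^{1/2}$, where $C$ may depend on all parameters except $\lambda$.

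\smallskip
1. We first show that, up to negligible terms,
\begin{equation}\label{step1}
\re(\cA_cZ,Z)_\varepsilon\ge-C_*\varepsilon(Z,Z)_\varepsilon-C_\varepsilon I(Z),
\end{equation}
where $C_*$ does not depend on $\varepsilon$. We go through \eqref{split}.

The terms $\Gamma\nu$ and $\Gamma(a\zeta)$ cancel up to $\Gamma[\partial_x^k,a]\zeta$, whose contribution is negligible. The coefficients $w$, $a-1$, $b$, $u_1-u_0(z)$ and their derivatives are $O(\beta)$. After integration by parts all transport terms therefore give $O(I(Z))$ and negligible terms, except for the commutator of $\partial_z^j$ with $u_0(z)\partial_x$. Its principal part contributes
$$
\varepsilon j\int_\Pi u_0'\,\big(\varepsilon^j\partial_x^{i+1}\partial_z^{j-1}\vartheta\big)\,\overline{\big(\varepsilon^{j+1}\partial_x^i\partial_z^j\vartheta\big)}\,dx\,dz=O(\varepsilon)(Z,Z)_\varepsilon .
$$

In $\cA_2$, the operator $[\Gamma,w]\Lambda^{-1}$ equals $w_x/2$ up to order $-1$. So this term and $w_x\zeta$ again give $O(I(Z))$ and negligible terms. The operator $a\partial_x\Lambda^2\omega_s$ is skew-adjoint up to order $-1$, and its contribution is negligible. The third component contributes at most $C\varepsilon\|\Psi\|_{k+1}(Z,Z)_\varepsilon^{1/2}$, and by \eqref{ell}
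$$
\|\Psi\|_{k+1}\le C\big(\|\partial_x^k\nu\|_0+\|Z\|_k^{1/2}\|Z\|_{k-1}^{1/2}\big).
$$

Finally, $\cA_3$ is negligible by Lemma \ref{Lell} and the trace inequality $\|f|_{z=0}\|_{k+1}^2\le C\|f\|_{k+2}\|f\|_{k+1}$. This proves \eqref{step1}.

\smallskip
2. Now we remove the term $I(Z)$. If $V=0$ it is absent, and we take $m=1$ below. Otherwise $c-u_1$ has the sign of $c$, and $|c-u_1|\ge c_0>0$. We put
$$
m(x)=\exp\Big(-K\operatorname{sgn}c\int_0^x\beta(s)\,ds\Big),\qquad \widetilde Z=mZ .
$$
The functions $m$ and $1/m$ are bounded with all derivatives. Commuting $m$ with the transport terms, we get
$$
m\cA_cZ=\cA_c\widetilde Z+K\beta\operatorname{diag}\big(|c-w|,|c-w|,|c-u_1|\big)\widetilde Z+\mathcal KZ ,
$$
where $\mathcal K$ consists of the commutators with the remaining terms. We claim that $\|\mathcal KZ\|_k^2\le C\|Z\|_k\|Z\|_{k-1}$. For the pseudodifferential terms this holds because their orders do not exceed $1/2$. The operator $\cA_3$ itself satisfies such an estimate. For the third component of $\cA_2$ we use that $[\Lambda^{-1},m]$ has order $-1/2$, and the identity
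$$
\Psi(\eta)[m\vartheta,mg]-m\Psi=\Psi(\eta)\big[2m'\Psi_X+m''\Psi,\ \eta_xm'\Psi|_{z=0}\big].
$$
The $H^{k+1}$ norm of its right-hand side is at most $C\|\Psi\|_k\le C\|Z\|_{k-1}$. This proves the claim.

We choose $\varepsilon$ with $C_*\varepsilon\le\mu/2$, and then $K$ with $Kc_0\ge C_\varepsilon$. Applying \eqref{step1} to $\widetilde Z$, we obtain
$$
\re\big(m(\cA_c-\lambda)Z,\widetilde Z\big)_\varepsilon\ge\frac\mu2(\widetilde Z,\widetilde Z)_\varepsilon-C\|Z\|_k^{3/2}\|Z\|_{k-1}^{1/2}.
$$
Interpolation of $\|Z\|_{k-1}$ gives \eqref{key}. The last assertion follows from the inequality $|\lambda|\,\|Z\|_0\le\|(\lambda-\cA_c)Z\|_0+C\|Z\|_1$.
\end{proof}

\subsection{The spectrum outside the imaginary axis}

We need two standard facts.

First, let $\lambda-\cA_c$ have closed range and finite-dimensional kernel for all $\lambda$ in a connected open set, and let it be invertible at one point of this set. Then it is Fredholm of index zero there, and its inverse is meromorphic with principal parts of finite rank \cite[Ch.~IV]{Ka}. For the half-plane $\re\lambda<0$ such a point exists, since $\cA_c$ generates a group.

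Second, let the resolvent of the generator of a semigroup in a Hilbert space exist and be bounded for $\re\lambda\ge\mu$. Then the semigroup is $O(e^{\mu t})$. This is the Gearhart--Pr\"uss theorem \cite{Pr}.

\begin{lemma}\label{Lflat}
Let $V=0$ and $k\ge1$. Then $\lambda-\cA_c$ is invertible in $\cH^k$ for $\re\lambda<0$. For every $\mu>0$,
\begin{equation}\label{GP}
\|e^{-t\cA(0)}Z\|_k\le C_{k,\mu}e^{\mu t}\|Z\|_k,\qquad t\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda$ and apply the Fourier transform in $x$. For each $\xi$ we obtain an operator in $\mathbb C^2\times H^k(-1,0)$, which depends continuously on $\xi$. It is the sum of the invertible operator
$$
\lambda-i\xi\operatorname{diag}(c,c,c-u_0(z))
$$
and a compact one. For $\xi=0$ it equals $\lambda$. For $\xi\ne0$ the function $\phi=\widehat\Psi$ corresponding to an element of its kernel solves \eqref{Ray} with the non-real speed $c+i\lambda/\xi$. By (S) we have $\phi=0$, and then the element is zero. So the inverse exists and is bounded on every interval $|\xi|\le\xi_0$.

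If $\widehat Z$ is supported in $|\xi|\ge\xi_0$ and $\xi_0$ is large, then the last term in \eqref{key} is absorbed by the left-hand side. Thus $\|Z\|_k\le C_\lambda\|(\lambda-\cA_c)Z\|_k$ for all $Z$, and the first fact gives invertibility. By Proposition \ref{Pkey} the resolvent is bounded for $\re\lambda\le-\mu$. The second fact gives \eqref{GP}.
\end{proof}

\begin{lemma}\label{Lspec}
Let $V$ be a solitary wave and let $k$ be large. Then the resolvent of $\cA_c$ in $\cH^k$ is meromorphic for $\re\lambda<0$. Its poles do not depend on $k$, and their root spaces are finite-dimensional subspaces of $\cH^\infty$. Each half-plane $\re\lambda\le-\mu<0$ contains finitely many poles, and the resolvent is bounded in it for large $|\lambda|$.
\end{lemma}

\begin{proof}
Let $F=(\lambda-\cA_c)Z$, $H=\cT(V)^{-1}Z$ and $G=d\cF(V)-d\cF(0)$. Then
$$
(\lambda-c\partial_x-d\cF(0))H=\cT(V)^{-1}F+GH .
$$
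By Lemma \ref{Lflat}, $\|Z\|_0\le C\|H\|_2\le C_\lambda(\|F\|_4+\|GH\|_3)$. Substituting this into \eqref{key}, we get
$$
\|Z\|_k\le C_\lambda\big(\|F\|_k+\|G\cT(V)^{-1}Z\|_3\big).
$$
We have $G=\int_0^1d^2\cF(sV)[V,\cdot]\,ds$. By \eqref{local} this operator maps $\cH^{k-1}$ into $\cH^4$ with the weight $\cosh(\alpha x)$, for small $\alpha>0$. So it is compact with values in $\cH^3$. Therefore $\lambda-\cA_c$ has closed range and finite-dimensional kernel, and the first fact applies. The assertion about the half-plane follows from Proposition \ref{Pkey}.

The resolvents for different $k$ coincide on $\cH^\infty$ for large negative $\lambda$, and hence for all $\lambda$. The same is true for their Laurent coefficients. The singular coefficients have finite rank and $\cH^\infty$ is dense, so their ranges do not depend on $k$.
\end{proof}

\subsection{Exponentially decaying solutions}\label{S33}

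We introduce the operators
$$
L_0=\partial_t-d\cF(0),\qquad L_j=\partial_t-d\cF(Q_j),\qquad L=\partial_t-d\cF(Q).
$$
Fix $\mu_0>0$. Let $\alpha>0$ be so small that $2\alpha$ is less than $\alpha_0/2$ and less than the decay rates of all waves, and that
$$
\sigma:=\frac\alpha2\min_{j\ne l}|c_j-c_l|\le\frac{\mu_0}2 .
$$
One more restriction on $\alpha$ appears in Lemma \ref{LJ}. Denote by $\cD_j(\mu)$ the set of $H$ such that
$$
e^{\alpha'(x-c_jt)}H\in\cD(\mu)\quad\text{for all }|\alpha'|<2\alpha .
$$
For example, $Q_j\in\cD_j(0)$. If $H\in\cD(\mu)$, then by interpolation it suffices to verify the weighted bounds in $\cH^0$.

Let $U(t)\in\cO$ be bounded in every $\cH^k$. We apply \eqref{local}, first with $(\alpha_1,\alpha_2)=(\alpha',0)$ and then with $\alpha_1=-\alpha_2=\alpha\operatorname{sgn}(c_j-c_l)$. This gives
\begin{align}
d^2\cF(U)[Q_j,H]&\in\cD_j(\mu)&&\text{if }H\in\cD(\mu),\label{B1}\\
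d^2\cF(U)[Q_l,H]&\in\cD(\mu+2\sigma)&&\text{if }H\in\cD_j(\mu),\ l\ne j .\label{B2}
\end{align}
By Taylor's formula
$$
L_0-L=\sum_jG_j,\qquad G_j=\int_0^1d^2\cF(sQ)[Q_j,\cdot]\,ds ,
$$
and there are similar formulas for $L_0-L_j$ and $L-L_j$. Hence
\begin{equation}\label{maps}
G_j,\ L_0-L_j:\ \cD(\mu)\to\cD_j(\mu),\qquad L-L_j:\ \cD_j(\mu)\to\cD(\mu+2\sigma).
\end{equation}
We will also use the following separation property:
\begin{equation}\label{sep}
\text{if $f_j\in\cD_j(\mu)$ for all $j$ and $\textstyle\sum f_j\in\cD(\mu+\sigma)$, then every $f_j\in\cD(\mu+\sigma)$.}
\end{equation}
Indeed, let $\chi_j$ be a cut-off function of the interval $|x-c_jt|\le\sigma t/\alpha$, with transition zones of unit length. Then all terms on the right-hand side of
$$
f_j=(1-\chi_j)f_j+\chi_j\sum_lf_l-\sum_{l\ne j}\chi_jf_l
$$
belong to $\cD(\mu+\sigma)$.

\begin{lemma}\label{LJ}
Let $\alpha$ be sufficiently small, depending on $\mu_0$. If $\mu\ge\mu_0/2$ and $f\in\cD(\mu)$, then the equation $L_0H=f$ has exactly one exponentially decaying solution $H=\cJ f$. It belongs to $\cD(\mu)$, and it belongs to $\cD_j(\mu)$ if $f$ does.
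\end{lemma}

\begin{proof}
By \eqref{GP} every exponentially decaying solution is given by
$$
\cT(0)H(t)=-\int_t^\infty e^{(t-s)\cA(0)}\cT(0)f(s)\,ds ,
$$
and this formula defines an element of $\cD(\mu)$.

Conjugation of $\cA(0)$ by $e^{\alpha'x}$ replaces $\xi$ by $\xi+i\alpha'$ in its symbol. The symbols of $\partial_x$ and $\Gamma$ have bounded derivatives in a complex strip. The remaining terms are bounded operators which depend holomorphically on $\alpha'$. So the conjugation changes $\cA(0)$ by an operator of norm $O(|\alpha'|)$ in $\cH^1$. By \eqref{GP} and Gronwall's inequality,
$$
\|e^{-\tau\cA(0)}Z\|_{1,\alpha'}\le Ce^{(\mu_0/8+C'|\alpha'|)\tau}\|Z\|_{1,\alpha'},\qquad\tau\ge0 .
$$
If $2\alpha(C'+\max|c_j|)\le\mu_0/8$, then the integral gives the required weighted bound.
\end{proof}

\begin{lemma}\label{Lone}
{\rm(i)} If $f\in\cD(\mu)$ and $0<\mu'<\mu$, then the equation $L_jH=f$ has a solution $H\in\cD(\mu')$.

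{\rm(ii)} Every element of $\cN_j$ is a finite sum of terms $t^pe^{\lambda t}V(x-c_jt,z)$, where $\lambda$ is a pole from Lemma \ref{Lspec} and $V\in\cH^\infty$.

{\rm(iii)} If $\mu\ge\mu_0/2$, $H\in\cD(\mu)$ and $L_jH\in\cD_j(\mu)$, then $H\in\cD_j(\mu)$.
\end{lemma}

\begin{proof}
In the frame of the wave the equation is $Z_t-\cA_cZ=F$, where $Z=\cT H$ and $F=\cT f$.

(i) We cut off $F$, so that it is defined for all $t$ and vanishes near $-\infty$. Let $\widetilde F$ be its Laplace transform. Choose $\mu''\in(\mu',\mu)$ so that the line $\re\lambda=-\mu''$ contains no poles, and put
\begin{equation}\label{Lap}
Z(t)=\frac1{2\pi i}\int_{\re\lambda=-\mu''}e^{\lambda t}(\lambda-\cA_c)^{-1}\widetilde F(\lambda)\,d\lambda .
\end{equation}
By Lemma \ref{Lspec} and the Plancherel theorem, $e^{\mu''t}Z\in L^2(\R;\cH^k)$ for all $k$. By the equation the same holds for $Z_t$. Hence $Z\in\cD(\mu'')$.

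(ii) Let $Z$ be an exponentially decaying solution of the homogeneous equation. Let $\chi(t)$ be a cut-off function equal to $1$ for large $t$. Then $\chi Z$ is given by \eqref{Lap} with $F=\chi'Z$ and a small $\mu''$. Here $\widetilde F$ is entire and decays rapidly in vertical strips. We move the line to the left past all poles. The difference between $Z$ and the sum of the residues belongs to $\cD(\infty)$ and solves the homogeneous equation. It vanishes by \eqref{energy}.

(iii) We have $H=\cJ(L_jH+(L_0-L_j)H)$. It remains to use \eqref{maps} and Lemma \ref{LJ}.
\end{proof}

The next proposition is the outcome of this section. Its essential feature is that the gain $\sigma$ does not depend on $\mu$.

\begin{proposition}\label{Pgain}
If $\mu\ge\mu_0$, $f\in\cD(\mu)$ and $0<\mu'<\mu$, then there exists $H\in\cD(\mu')$ such that $LH-f\in\cD(\mu+\sigma)$.
\end{proposition}

\begin{proof}
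We may assume that $\mu'\ge\mu-\sigma$, so that $\mu'\ge\mu_0/2$. Let $H_0=\cJ f$. Then $LH_0=f-\sum G_jH_0$, and $G_jH_0\in\cD_j(\mu)$. By Lemma \ref{Lone}(i) and (iii) there exist $H_j\in\cD_j(\mu')$ with $L_jH_j=G_jH_0$. For $H=H_0+\sum H_j$ we obtain from \eqref{maps}
\[
LH-f=\sum_j(L-L_j)H_j\in\cD(\mu'+2\sigma).\qedhere
\]
\end{proof}

\section{Multi-solitary waves}\label{S4}

\subsection{From approximate to exact solutions}

Put $Q^j=\sum_{l<j}Q_l$. For every map $E$ from Lemma \ref{Ltame},
\begin{equation}\label{sum}
E(Q)-\sum_jE(Q_j)=\sum_j\int_0^1\!\!\int_0^1d^2E(sQ^j+s'Q_j)[Q^j,Q_j]\,ds\,ds' .
\end{equation}
As in \eqref{B2}, the right-hand side decays exponentially. Taking $E=a-1$ and using \eqref{Tay}, we find that $a(Q(t))\ge2a_0>0$ for large $t$.

Both main theorems will be derived from the following one.

\begin{theorem}\label{T3}
Suppose that $U-Q\in\cD(\mu_1)$ and $\cE(U)\in\cD(\mu)$, where $\mu_1,\mu>0$. Then for every $\mu'\in(0,\mu)$ there exists a solution $U'$ of \eqref{eq} with $U'-U\in\cD(\mu')$.
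\end{theorem}

\begin{proof}
1. \emph{An approximation of infinite order.} We take $\mu_0=\min(\mu_1,\mu')$ in Sect.~\ref{S33}. After $\sigma$ is fixed, we increase $\mu'$ so that $\mu-\mu'\le\sigma$.

Let $U_0=U$, and suppose that $U_i-Q\in\cD(\mu_0)$ and $\cE(U_i)\in\cD(\mu+i\sigma)$. Proposition \ref{Pgain} gives $H_i\in\cD(\mu'+i\sigma)$ such that $LH_i+\cE(U_i)\in\cD(\mu+(i+1)\sigma)$. This relation shows that also $\partial_tH_i\in\cD(\mu'+i\sigma)$. For $U_{i+1}=U_i+H_i$ we have
$$
\cE(U_{i+1})=\cE(U_i)+LH_i-\int_0^1\big(d\cF(U_i+sH_i)-d\cF(Q)\big)H_i\,ds .
$$
The integral belongs to $\cD(\mu'+i\sigma+\mu_0)$, which is contained in $\cD(\mu+(i+1)\sigma)$. So the construction can be continued.

Let $\chi$ be smooth, with $\chi(t)=0$ for $t<0$ and $\chi(t)=1$ for $t>1$. Choose $T_i\to\infty$ so that
$$
\|H_i\|_i+\|\partial_tH_i\|_i\le2^{-i}e^{-i\sigma t}\quad\text{for }t\ge T_i .
$$
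Then $U^a=U+\sum_i\chi(t-T_i)H_i$ satisfies
$$
U^a-U\in\cD(\mu'),\qquad\cE(U^a)\in\cD(\infty).
$$

\smallskip
2. \emph{Estimates for one Newton step.} On a half-line $[T,\infty)$ we use the norms
$$
[f]_{k,M}=\sup_{t\ge T}e^{Mt}\|f(t)\|_k,\qquad |W|_{k,M}=[W]_{k,M}+[W_t]_{k,M}.
$$
Let $\ell=10\ell_1$. If $T$ is large and $|W|_{2\ell,1}\le1$, then $U^a+W$ satisfies the assumptions of Lemma \ref{Lenergy} with fixed $a_0$ and $K_1$. With the constants from \eqref{energy} we put
$$
M_k=1+\max_{p\le k+\ell}C_p,\qquad M=M_{21\ell}.
$$
We call $W$ \emph{admissible} if $|W|_{2\ell,M}\le1$ and all norms $|W|_{k,M'}$ are finite. The constants below depend neither on the admissible $W$ nor on $T$.

Let $W$ be admissible, $\widehat U=U^a+W$ and $\cE=\cE(\widehat U)$. Since $\cE(U^a)\in\cD(\infty)$, estimate \eqref{tame} gives, for all $k$ and $M'$,
\begin{equation}\label{N1}
[\cE]_{k,M'}\le C_{k,M'}(1+|W|_{k+\ell,M'}).
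\end{equation}
In particular $[\cE]_{\ell,M}\le C$.

We solve the equation $Z_t=\cA(\widehat U)Z+F$, where $F=-\cT(\widehat U)\cE$, by Duhamel's integral over $[t,\infty)$. It converges and defines $Z\in\cD(\infty)$, because $F\in\cD(\infty)$. For $M'\ge M_k$, Gronwall's inequality applied to \eqref{energy} gives
$$
[Z]_{k,M'}\le C\big([F]_{k,M'}+[W]_{k+\ell_1,M'}[F]_{0,M}\big).
$$
By the choice of $M_k$, this remains true with $k$ replaced by any $p\le k+\ell$. Let $H=\cT(\widehat U)^{-1}Z$. By \eqref{good},
\begin{equation}\label{N2}
H_t-d\cF(\widehat U)H=-\cE+e(\widehat U)[\cE,H].
\end{equation}
We estimate $F$ and $H$ by \eqref{prod} and \eqref{tame}, and $H_t$ by \eqref{N2}. This gives
\begin{equation}\label{N3}
|H|_{k,M'}\le C_{k,M'}\big([\cE]_{k+\ell,M'}+|W|_{k+\ell,M'}[\cE]_{\ell,M}\big),\qquad M'\ge\max(M,M_k).
\end{equation}
From \eqref{N1} and \eqref{N3} we obtain, for the same $M'$,
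\begin{equation}\label{N4}
|H|_{\ell,M}\le C[\cE]_{2\ell,M},\qquad|H|_{k,M'}\le C_{k,M'}(1+|W|_{k+2\ell,M'}).
\end{equation}

Let $S_\theta$, $\theta\ge1$, be the usual smoothing operators in $(x,z)$, so that
$$
\|S_\theta f\|_{k+p}\le C\theta^p\|f\|_k,\qquad\|(I-S_\theta)f\|_k\le C\theta^{-p}\|f\|_{k+p}.
$$
If $W+S_\theta H$ is admissible, then \eqref{N2}, \eqref{N4} and Taylor's formula give
\begin{equation}\label{N5}
[\cE(\widehat U+S_\theta H)]_{0,M}\le C\big([\cE]_{2\ell,M}^2+\theta^{-18\ell}|H|_{19\ell,M}\big).
\end{equation}

\smallskip
3. \emph{The iteration.} Let $\tau_0$ be large, $\tau_{i+1}=\tau_i^{3/2}$ and $\theta_i=\tau_i^{1/(6\ell)}$. We put $W_0=0$ and $W_{i+1}=W_i+S_{\theta_i}H^{(i)}$, where $H^{(i)}$ is the function from step 2 corresponding to $W_i$. Let $\cE^{(i)}=\cE(U^a+W_i)$. We prove by induction that $W_i$ is admissible and
\begin{equation}\label{ind}
[\cE^{(i)}]_{0,M}\le\tau_i^{-1},\qquad1+|W_i|_{21\ell,M}\le\tau_i .
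\end{equation}
For $i=0$ this holds if $T$ is chosen large, after $\tau_0$ has been fixed.

Suppose that it holds up to $i$. By \eqref{N1}, $[\cE^{(i)}]_{20\ell,M}\le C\tau_i$. Interpolation gives $[\cE^{(i)}]_{2\ell,M}\le C\tau_i^{-4/5}$. By \eqref{N4},
\begin{equation}\label{small}
|W_{i+1}-W_i|_{2\ell,M}\le C\theta_i^\ell\tau_i^{-4/5}\le\tau_i^{-1/2}.
\end{equation}
Since $\sum\tau_i^{-1/2}\le1$, the function $W_{i+1}$ is admissible. Furthermore $|H^{(i)}|_{19\ell,M}\le C\tau_i$. Using also \eqref{N5}, we get
$$
1+|W_{i+1}|_{21\ell,M}\le C\theta_i^{2\ell}\tau_i=C\tau_i^{4/3},\qquad[\cE^{(i+1)}]_{0,M}\le C\big(\tau_i^{-8/5}+\tau_i^{-2}\big).
$$
For large $\tau_0$ this is \eqref{ind} for $i+1$. Thus $W_i$ converges to some $W$ in the norm $|\cdot|_{2\ell,M}$, and $U'=U^a+W$ solves \eqref{eq}.

\smallskip
4. \emph{Regularity and decay.} Let $k\ge2\ell$ and $M'\ge\max(M,M_k)$. By \eqref{N4},
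$$
1+|W_{i+1}|_{k,M'}\le C_{k,M'}\tau_i^{1/3}(1+|W_i|_{k,M'}).
$$
Since $\prod_{p<i}\tau_p^{1/3}\le\tau_i^{2/3}$, it follows that $|W_i|_{k,M'}\le C\tau_i$. Interpolating with \eqref{small}, we obtain
$$
|W_{i+1}-W_i|_{k/5,M'/5}\le C\tau_i^{3/10}\tau_i^{-2/5}=C\tau_i^{-1/10}.
$$
Here $k$ and $M'$ can be arbitrarily large. Hence $W\in\cD(\infty)$ on the same half-line, and $U'-U\in\cD(\mu')$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

We have $\cE(Q)=\sum\cF(Q_j)-\cF(Q)$. By \eqref{sum} and \eqref{B2} this function belongs to $\cD(2\sigma)$, for any choice of $\mu_0$ in Sect.~\ref{S33}. It remains to apply Theorem \ref{T3} to $U=Q$. Smoothness in $t$ follows from the equation. \qed

\subsection{Proof of Theorem \ref{T2}}

(i) Let $\rho=\rho(N)$ and $\overline N=\sum N_j$. Choose $\mu_0\in(0,\rho)$ such that $U-Q\in\cD(\mu_0)$. By Lemma \ref{Lone}, $N_j\in\cD_j(\mu)$ for $\mu_0/2\le\mu<\rho$. By Taylor's formula and \eqref{maps}, for these $\mu$
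$$
\cE(U+\overline N)-L\overline N\in\cD(\mu+\mu_0),\qquad L\overline N=\sum_j(L-L_j)N_j\in\cD(\mu+2\sigma).
$$
Hence $\cE(U+\overline N)\in\cD(\rho+\sigma)$. Theorem \ref{T3} gives a solution $U'$ with $U'-U-\overline N\in\cD(\rho+\sigma/2)$.

If $U'=U$, then $\overline N\in\cD(\rho+\sigma/2)$. By \eqref{sep} every $N_j$ then belongs to this class, which contradicts the definition of $\rho$.

\smallskip
(ii) Let $H=U'-U$. We first show that $H\notin\cD(\infty)$. By \eqref{good} the function $Z=\cT(U)H$ satisfies $Z_t=\cA(U)Z+F$, where
$$
F=\cT(U)\big(\cF(U+H)-\cF(U)-d\cF(U)H\big).
$$
Since $H$ is bounded in every $\cH^k$, we have
$$
\|F\|_1\le C\|H\|_\ell^2\le C\|H\|_0\|H\|_{2\ell}\le C\|Z\|_1 .
$$
So \eqref{energy} gives $|e_1'|\le Ce_1$. Therefore a nonzero $Z$ cannot decay faster than every exponential.

Choose $\mu_0>0$ such that $U-Q$ and $U'-Q$ belong to $\cD(\mu_0)$. Let $\mu_*<\infty$ be the supremum of those $\mu$ for which $H\in\cD(\mu)$. We take $\mu\ge\mu_0$ such that $H\in\cD(\mu)$ and $\mu+\sigma/2>\mu_*$. By Taylor's formula $LH\in\cD(\mu+\mu_0)\subset\cD(\mu+2\sigma)$. Since $L_0H=LH+\sum G_jH$, Lemma \ref{LJ} gives
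$$
H=H_0+\sum_jH_j,\qquad H_0=\cJ LH\in\cD(\mu+2\sigma),\qquad H_j=\cJ G_jH\in\cD_j(\mu).
$$
By \eqref{maps}, $L_jH_j=G_jH-(L_0-L_j)H_j\in\cD_j(\mu)$, and
$$
\sum_jL_jH_j=LH-LH_0-\sum_j(L-L_j)H_j\in\cD(\mu+2\sigma).
$$
Hence $L_jH_j\in\cD(\mu+\sigma)$ by \eqref{sep}. By Lemma \ref{Lone}(i) there exist $N_j\in\cN_j$ with $H_j-N_j\in\cD(\mu+\sigma/2)$. Thus
$$
H-\sum_jN_j\in\cD(\mu+\sigma/2).
$$
Since $\mu+\sigma/2>\mu_*$, we have $N\ne0$ and $\rho(N)\le\mu_*$. This proves \eqref{class}. \qed

\end{document}
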